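\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\def\alg{\operatorname{alg}}
\def\sep{\operatorname{sep}}
\def\perf{\operatorname{perf}}
\def\id{\operatorname{id}}
\def\Gal{\operatorname{Gal}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\KK{\mathbb K}
\def\UU{\mathbb U}
\def\ZZ{\mathbb Z}
\def\ns{{}^*}

\begin{document}

\title{Isotrivial Bombieri-Lang for covers of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Y$ be a variety over a global function field $K$ that is finite over an abelian variety defined over the field of constants.
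It is shown that the points of $Y(K)$ of height at most $T$ are covered by $O((\log T)^m)$ sets of the form $\phi(B(K))$, where $\phi$ is a morphism from an abelian variety $B$ to $Y$.
In particular, only polylogarithmically many of them lie outside the images of nonconstant such morphisms.
This is the Bombieri-Lang conjecture for $Y$, with the allowance that must be made for Frobenius orbits.
No smoothness, separability or tameness is assumed.
It follows that the number of rational points of height at most $T$ is $T^{r/2}$, for an integer $r$, up to a power of $\log T$.
This extends the sparseness and gap theorems of the isotrivial Mordell-Lang problem from subvarieties to arbitrary finite covers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Our subject is the set $Y(K)$ of rational points of a variety $Y$ over a global function field $K$, when $Y$ has a finite morphism $\pi$ to an abelian variety $A$ defined over the constant field $\mathbb F_q$.
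If $\pi$ is a closed immersion then this is the {\em isotrivial} Mordell-Lang problem, the case set aside in Hrushovski's theorem~\cite{udi}, and it is well understood.
Moosa and Scanlon~\cite{fsets} showed that $Y(K)$ is an $F$-set, built out of finitely many subgroups and Frobenius orbits.
Bell and Moosa~\cite{bm} showed that such sets are recognised by finite automata and are sparse modulo those subgroups.
With Ghioca~\cite{bgm} they made the description effective, and deduced that the number of points of height at most $T$ is either $O((\log T)^m)$ or at least a constant times~$\sqrt T$.

For other finite morphisms, such as ramified covers of $A$, the question belongs to the Bombieri-Lang conjecture.
Over function fields of characteristic zero it has been answered by Yamanoi~\cite{yam15} for constant $Y$, and by Xie and Yuan~\cite{xy1,xy2} and Gao~\cite{gao} in general.
Their proofs rest on entire curves.
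In characteristic $p$ there are results for curves~\cite{samuel} and for varieties with ample cotangent bundle~\cite{gr}, but we know of none for covers of abelian varieties over finite fields in general.
Here Frobenius orbits rule out finiteness away from the special locus, and the best bound one can ask for is a power of $\log T$.

We prove that bound, and describe the remaining points.
Theorem~\ref{main} says that {\em the points of $Y(K)$ of height at most $T$ lie in the union of $O((\log T)^m)$ sets $\phi(B(K))$, where $B$ is a possibly trivial abelian subvariety of $A$ and $\phi:B\to Y$ is a morphism over $K$}.
The growth rate of $Y(K)$ follows, up to logarithms (Corollary~\ref{count}).
When $A$ is geometrically simple the points not accounted for by $A$ itself lie over finitely many sums of Frobenius orbits (Corollary~\ref{simple}).
In general there is a phenomenon that subvarieties do not exhibit: infinitely many different $B$ may be needed, because the ramification contributed by a point can cancel that contributed by its Frobenius images.
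Section~\ref{covers} gives an example.
The proof amounts to showing that no other cancellation occurs.

We argue with a nonstandard rational point.
Informally, it has an expansion in base Frobenius, in the sense of~\cite{bm}, of infinite length.
In Section~\ref{flats} we attach to it certain algebraically closed fields, called {\em flats}, each with a {\em level} and a {\em top} that record where the expansions begin and end.
The main diophantine step is Theorem~\ref{key}: a rational element of a flat can be written in terms of division points, elements of higher level, and elements of lower top.
It is prepared in Section~\ref{taylor} and proved in Section~\ref{rational}.
As in Buium's work~\cite{buium}, we use that rational points satisfy differential equations.
The estimate in codimension two adapts an idea of Yamanoi~\cite{yam04}, and playing such an estimate against the ramification divisor is also the strategy of~\cite{gao}.
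The positivity that we need comes from the moduli of curves, which allows for wild ramification.

One would like to shift the resulting pieces by Frobenius and repeat.
Two further arguments make this process terminate.
The first, in Section~\ref{independence}, is an independence theorem for the algebraic closures of the function fields of the quotients of an abelian variety.
It uses an analogue of an idempotent of Kov\'acs~\cite{kovacs}.
The second, in Section~\ref{bl}, is a pigeonhole argument that disposes of everything definable from integers of size $O(\log T)$.

The proof is not effective, and it bounds the number of sets $\phi(B(K))$ without listing them.
We also leave open the cases of tori and of fields of higher transcendence degree.

\bigskip
\section{From subvarieties to finite covers}
\label{covers}

\noindent
Throughout, $K$ is a function field in one variable with constant field $\mathbb F_q$ of characteristic $p$, and $k:=\mathbb F_q^{\alg}$.
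Let $A$ be an abelian variety over $\mathbb F_q$ with Frobenius endomorphism $F$.
The group $A(K)$ is finitely generated, with torsion subgroup $A(\mathbb F_q)$.
By a {\em sum of $F$-orbits} we mean a set
$$\{a_0+F^{\delta_1n_1}a_1+\cdots+F^{\delta_rn_r}a_r:n_1,\dots,n_r\geq 0\}$$
where $a_i\in A(K^{\alg})$ and $\delta_i>0$.
We use the theorem of~\cite{fsets} as formulated in~\cite[Theorem~1.1]{bgm}.

\begin{fact}[Isotrivial Mordell-Lang]
\label{ml}
If $X\subseteq A$ is a closed subvariety over $K$, then $X(K)$ is a finite union of sets $S+\Gamma$, where $S$ is a sum of $F$-orbits and $\Gamma$ is a subgroup of $A(K)$.
\end{fact}

Now let $\pi:Y\to A_K$ be a finite morphism of $K$-schemes, not necessarily surjective.
The {\em height} of $y\in Y(K)$ is the N\'eron-Tate height of $\pi(y)$, for a fixed ample symmetric line bundle.

\begin{definition}[Lifted cosets]
A {\em lifted coset} is a subset of $Y(K)$ of the form $\phi(B(K))$, where $B\leq A$ is an abelian subvariety over $\mathbb F_q$ and $\phi:B_K\to Y$ is a $K$-morphism such that $\pi\phi(\mu)=a+N\mu$ for some $a\in A(K)$ and $N\geq 1$.
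Its {\em direction} is $B$ and its {\em rank} is the rank of $B(K)$.
\end{definition}

Singletons are lifted cosets.
The following examples show what a description of $Y(K)$ by lifted cosets has to allow for.

\begin{example}
\label{curves}
Let $C$ be a curve of genus at least two over $\mathbb F_q$, embedded in its Jacobian.
Take $K=\mathbb F_q(C)$ and $Y=C^m$.
All lifted cosets are singletons, and the Frobenius images of the generic point of $C$ give on the order of $(\log T)^m$ points of height at most $T$.
\end{example}

\begin{example}
Suppose $p$ is odd, $A_0$ is an elliptic curve over $\mathbb F_q$, and $K=\mathbb F_q(A_0)$.
Let $f$ be a rational function on $A_0$ over $\mathbb F_q$ with a simple zero, and let $Y$ be the normal double cover of $A=A_0^2$ given by $z^2=f(x_1)f(x_2)$.
Since $f(x)f(F^nx)=f(x)^{q^n+1}$ is a square, the graph $B_n$ of $F^n$ lifts to $Y$ for every $n$.
No lifted coset has direction $A$, as $f(a_1+N\mu_1)f(a_2+N\mu_2)$ always has a zero of odd order.
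A coset of a proper abelian subvariety other than $B_n$ meets $B_n(K)$ in at most $|A(\mathbb F_q)|$ points, whereas $B_n(K)$ has $\gg\sqrt T$ points of height at most $T$.
So, in coverings by polylogarithmically many lifted cosets, each $B_n$ must occur as a direction once $T$ is large.
\end{example}

\bigskip
\section{Nonstandard points and flats}
\label{flats}

\noindent
Fix a countable set containing $\ZZ$, $K^{\alg}$, codes for all varieties and morphisms over $K^{\alg}$, and algebraic closures of their function fields.
Equip it with all functions and relations, and let $\mathfrak N$ be a sufficiently saturated and homogeneous elementary extension.
We write $\ns X$ for the extension of a standard set $X$.
Unless we say ``internal", words like {\em finite} and {\em algebraic} have their ordinary meaning, and abelian varieties and their homomorphisms are standard and defined over $k$.
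By $a=O(b)$ we mean that $|a|\leq Nb$ for some standard $N$, and by $a=o(b)$ that $N|a|\leq b$ for all standard $N$.

Letting $L$ range over the finite extensions of $K$, set
$$\KK:=\bigcup_L\ns(L^{\perf}),\qquad \UU:=\KK^{\alg}\subseteq\ns(K^{\alg}).$$
Let $\sigma$ be the $p$-power map.
For every $n\in\ns\ZZ$, $\sigma^n$ is an automorphism of $\KK$ and of $\UU$, and we refer to applying it as {\em twisting}.

Let $h$ be the absolute logarithmic height on $K^{\alg}$.
To $f\in\UU\setminus k$ we attach two elements of the ordered group $\ns\ZZ/\ZZ$.
Its {\em level} is the class of the greatest $n$ such that $\sigma^{-n}f\in\ns(K^{\sep})$, and its {\em top} is the class of $\lfloor\log_ph(f)\rfloor$.
Elements of $k$ have level $+\infty$ and top $-\infty$.
Twisting by $\sigma^n$ adds $n$ to both invariants.
An element of $\Gal(\UU/\KK)$ agrees on any finite set with an internal automorphism over $\ns K$, so it commutes with twisting and preserves level and top.

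We write $\UU^{\geq a}$ and $\UU^{>a}$ for the sets of elements of level $\geq a$ and $>a$, and $\UU_{\leq b}$ and $\UU_{<b}$ for those of top $\leq b$ and $<b$.
These are algebraically closed fields, and $\UU^{\geq0}=(\ns K)^{\alg}$.
The level of a tuple, or of a subfield of finite transcendence degree, is the least level of its elements, and its top is the greatest top.
If $i$ is the class of $n$, put $K_i:=\sigma^n(K^{\alg})$.
By the Northcott property,
\begin{equation}
\label{northcott}
\UU^{\geq i}\cap\UU_{\leq i}=K_i,\qquad \UU^{\geq i}\cap\UU_{<i}=k.
\end{equation}
In particular the $K_i$ are algebraically independent over $k$.
We let $c_i\in C_i(K_i)$ denote a generic point of some smooth projective curve $C_i$ over $k$ of genus at least two, and we feel free to replace $C_i$ by a finite cover.
For finite $I\subset\ns\ZZ/\ZZ$, put $c_I:=(c_i)_{i\in I}$.

\begin{definition}[Sparse and free points]
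Let $B$ be an abelian variety and $x\in B(\KK)$.
We say $x$ is {\em sparse} if it is a finite sum $\sum_i\gamma_i$ with $\gamma_i\in B(K_i)$.
We say it is {\em free} if $\psi x$ is not sparse for any nonzero homomorphism $\psi$ from $B$ to an abelian variety.
\end{definition}

The level and top of a sparse point are the least and greatest $i$ with $\gamma_i\notin B(k)$.
As $B(L)/NB(L)$ is finite, $B(\KK)$ is divisible.
By Poincar\'e reducibility, every point of $B(\KK)$ is, up to isogeny, a pair consisting of a free point and a sparse point.

\begin{proposition}
\label{generic}
A free point $x\in B(\KK)$ is generic in $B$ over the compositum of all the $K_i$.
\end{proposition}

\begin{proof}
Let $X$ be the locus over $k$ of $\xi=(c_I,x)$ in $\prod_i\operatorname{Jac}(C_i)\times B$.
After twisting, $\xi$ is rational over some $\ns L$, and we may assume that everything else is defined over the constant field of $L$.
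By Fact~\ref{ml}, $\xi\in\ns(S+\Gamma)$ for some $S+\Gamma\subseteq X$.
Let $H$ be the identity component of the Zariski closure of $\Gamma$.
Like every abelian subvariety, it is defined over $k$.
By transfer $\xi+H\subseteq X$, so $H\subseteq B$ as the $C_i$ have genus at least two.
But $x$ is sparse modulo $H$, so $H=B$.
Hence $X=\prod_iC_i\times B$.
\end{proof}

\begin{definition}[Flats]
A {\em flat} is a field $E=k(c_I,x)^{\alg}$ with $I$ finite and $x\in B(\KK)$ free.
Its {\em rank} is $\dim B$, and its {\em span} is the algebraic closure of the compositum of $E$ and all the $K_i$.
We denote by $\Omega_E$ the field generated by the $K_i$ for $i\in I$ and the division points of $x$.
\end{definition}

The field $\Omega_E$ is perfect and is contained in $\KK$, and $E$ is its algebraic closure.

\begin{remark}
\label{joins}
Splitting points into free and sparse parts, we obtain the following from Proposition~\ref{generic}.
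If a $\KK$-point $u$ of an abelian variety has coordinates in the span of $k(c_I,x)^{\alg}$, then $Nu-\psi x$ is sparse for some $N\geq 1$ and some homomorphism~$\psi$.
Finitely many flats $E_l$ are contained in a flat $k(c_I,v)^{\alg}$, their {\em join}, whose span is generated by their spans, whose level is the least of their levels, and whose top is the greatest of their tops.
Each $E_l$ is contained in a flat $k(c_I,\psi_lv)^{\alg}$ with the same span as $E_l$.
We can take $v$ to have the free point of any one given $E_l$ as a component.
\end{remark}

\bigskip
\section{Independence of algebraic closures}
\label{independence}

\noindent
This section is purely geometric.
We write composita of fields as products, and recall from Galois theory that if $E$ is Galois over $E_0$ then
\begin{equation}
\label{modular}
NE\cap N'=N(E\cap N')\qquad\text{and}\qquad E\cap MN=M(E\cap N)
\end{equation}
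whenever $E_0\subseteq N\subseteq N'$ and $E_0\subseteq M\subseteq E$.

Let $x$ be a generic point over $k$ of an abelian variety $B$.
The opposite of the category of abelian varieties up to isogeny is semisimple and $\mathbb Q$-linear.
Let $V$ be its object corresponding to $B$.
Subobjects $U\subseteq V$ correspond to quotients $B_U$ of $B$ by abelian subvarieties, and we put $\dim U:=\dim B_U$.
Let $x_U$ be the image of $x$ in $B_U$, let $\Omega_U$ be the field generated over $k$ by its division points, and set
$$E_U:=k(x_U)^{\alg},\qquad\Omega:=\Omega_V.$$
A morphism $\phi:V\to U$ is an element $\phi^*$ of $\Hom(B_U,B)\otimes\mathbb Q$.
The image of $\phi^*(x_U)$ in $B_{U'}$ generates a field whose algebraic closure is $E_{\phi(U')}$.

\begin{lemma}
\label{retract}
If $\rho:V\to U$ is a retraction, then $E_U\cap\Omega\prod_jE_{U_j}\subseteq\Omega_U\prod_jE_{\rho(U_j)}$.
\end{lemma}

\begin{proof}
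Up to isogeny $x=(x_U,x')$, where $x'=x_{\ker\rho}$.
Write a given element of $E_U$ in terms of finitely many elements of $\Omega$ and the $E_{U_j}$.
Now apply a specialisation over $E_U$ that takes $x'$ to a sufficiently general $k$-point.
\end{proof}

Usually no single retraction lowers the dimension of every $U_j$.
However, a formal linear combination of morphisms can do the job.
For vector spaces over finite fields this is related to the idempotent of Kov\'acs~\cite{kovacs}; see also~\cite{kuhn}.
We extend restriction and composition of morphisms linearly to formal combinations.

\begin{lemma}
\label{kov}
Let $\ell$ be any prime, and let $U_1,\dots,U_r\subseteq V$ be subobjects that do not contain $U$.
There is $\xi\in\mathbb F_\ell[\Hom(V,U)]$ whose restriction to each $U_j$ is zero, and whose restriction to $U$ is $[\id]$ plus a combination of non-invertible maps.
\end{lemma}

\begin{proof}
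We may assume $r\geq 1$, so that $U\neq 0$.
We use induction on $\dim U$.

Suppose first that $V=U$, and argue by a second induction on the multiset of the $\dim U_j$.
We may assume the $U_j$ are distinct and that $U_1$ has the greatest dimension.
The first induction gives $\xi_1\in\mathbb F_\ell[\Hom(U,U_1)]$ as in the lemma for $U_1$ and the list $U_2,\dots,U_r$.
Then $[\id]-\xi_1\in\mathbb F_\ell[\End U]$ restricts to the inclusion on $U_2,\dots,U_r$.
On $U_1$ it restricts to a combination of maps whose images have dimension less than $\dim U_1$.
The second induction gives $\xi'$ that kills these images and $U_2,\dots,U_r$.
Take $\xi=\xi'\circ([\id]-\xi_1)$.

In general, let $\xi_0\in\mathbb F_\ell[\End U]$ be given by the previous case for the $U\cap U_j$.
Regard $\mathbb F_\ell[\Hom(-,U)]$ as the group algebra of the additive group, so that restrictions are ring homomorphisms.
Since the groups are uniquely divisible, these rings are perfect.
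So $\xi_0=\eta^{\ell^r}$, where $\eta$ also kills every $U\cap U_j$.
An endomorphism of $U$ that vanishes on $U\cap U_j$ extends to a morphism $V\to U$ that vanishes on $U_j$.
Hence $\eta$ lifts to some $\eta_j\in\mathbb F_\ell[\Hom(V,U)]$ that kills $U_j$.
Take $\xi=\eta_1\cdots\eta_r\cdot\eta_1^{\ell^r-r}$.
\end{proof}

\begin{proposition}
\label{disjoint}
Fix $d$, and let $R:=\Omega\prod_{\dim U<d}E_U$.
The fields $RE_U$ with $\dim U=d$ are linearly disjoint over $R$.
\end{proposition}

\begin{proof}
Suppose not, and take a minimal dependent family $N_j=RE_{U_j}$, $1\leq j\leq r$.
Then $N_1\cap N_2\cdots N_r$ contains a Galois extension of $R$ with simple group.
There is a retraction onto $U_1$ that is not injective on $U_2$, so Lemma~\ref{retract} and~\eqref{modular} show that $r\geq 3$.
By minimality $\Gal(N_2\cdots N_r/R)$ is the direct product of the $\Gal(N_j/R)$, and each factor maps onto our simple group.
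That group is therefore cyclic of prime order $\ell$.
We obtain a relation
$$\alpha_1+\cdots+\alpha_r=0$$
on $\Gal(E_V/R)$ between continuous homomorphisms $\alpha_j:\Gal(N_j/R)\to\mathbb F_\ell$, with $\alpha_1\neq0$.

The group $\Gal(E_V/\Omega)$ acts on such relations by conjugation.
By minimality a relation is determined by any one of its terms, and $\Gal(E_V/\Omega E_{U_j})$ fixes the $j$th term.
By Lemma~\ref{retract} and~\eqref{modular}, the intersection of the fields $\Omega E_{U_j}$ is $\Omega k'$, where $k':=E_{U_0}$ and $U_0:=\bigcap_jU_j$.
So the stabiliser of our relation, which is open, contains $\Gal(E_V/\Omega k')$.
Write $V=U_0\oplus V'$ and $U_j=U_0\oplus U_j'$ with $U_j'\subseteq V'$.
After an isogeny we may assume that $x=(x_0,x')\in B_{U_0}\times B_{V'}$, and that the $\alpha_j$ are invariant under all automorphisms over $k'(x')$.
Note that $k'\subseteq R$.

Let $x_j'$ be the image of $x'$ in $B_{U_j'}$.
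Choose finite Galois extensions $M_j$ of $k'(x_j')$ such that $\alpha_j$ factors through $\Gal(M_j/M_j\cap R)$.
It is invariant under conjugation by $\Gal(M_j/k'(x_j'))$.
Put $M:=k'(x')M_1\cdots M_r$ and $S:=M\cap R$, so that $\sum_j\alpha_j=0$ on $\Gal(M/S)$.

Let $\xi=\sum_\phi n_\phi[\phi]\in\mathbb F_\ell[\Hom(V',U_1')]$ be given by Lemma~\ref{kov} for $U_2',\dots,U_r'$.
For each $\phi$ that occurs put
$$x_\phi:=\phi^*(x_1')+e\ \in\ B_{V'}(\Omega),$$
where one division point of $x_1'$ is used to clear all denominators, and $e\in B_{V'}(k)$.
By choosing $e$ general we can put all the $x_\phi$ in any prescribed dense open set.
In particular, $M$ and the $M_j$ define covers that are \'etale over $x_\phi$ and its images.
The fibre over $x_\phi$ then gives a homomorphism $\rho_\phi:\Gal(E_V/R)\to\Gal(M/k'(x'))$, up to conjugacy.

A primitive element of $S$ is a polynomial over $k'(x')$ in elements of $\Omega$ and of fields $E_U$ with $\dim U<d$.
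When $x'$ is specialised to $x_\phi$, these go to elements of the same kinds, hence into $R$.
So $\rho_\phi$ takes values in $\Gal(M/S)$, and $\sum_j\alpha_j\rho_\phi=0$.
By conjugation invariance $\alpha_j\rho_\phi$ depends only on the image of $x_\phi$ in $B_{U_j'}$, and so only on $\phi|_{U_j'}$.
It is zero if $\phi|_{U_j'}$ is not injective, as the fibre of $M_j$ is then rational over~$R$.
Multiplying by $n_\phi$ and summing over $\phi$, we are left with the single term in which $j=1$ and $\phi|_{U_1'}=\id$.
Thus the translate of $\alpha_1$ by $e$ is zero.
But translation by $e$ extends to an automorphism of $E_V$ over $k'$ that preserves $R$.
So $\alpha_1=0$, a contradiction.
\end{proof}

\begin{theorem}
\label{indep}
For all subobjects $U,U_1,\dots,U_r$ of $V$,
$$E_U\cap\Omega E_{U_1}\cdots E_{U_r}\subseteq\Omega_UE_{U\cap U_1}\cdots E_{U\cap U_r}.$$
\end{theorem}

\begin{proof}
Say that $U$ is {\em independent} of a finite set $\mathcal W$ of subobjects if
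$$E_U\cap\Omega\prod_{W\in\mathcal W}E_W\subseteq\Omega_U\prod_{U'\subsetneq U}E_{U'}.$$
Suppose $z$ belongs to the left-hand side, and that some $W\in\mathcal W$ is independent of $(\mathcal W\setminus\{W\})\cup\{U\}$.
By~\eqref{modular} we can then replace $W$ by finitely many of its proper subobjects without losing $z$.
Any sequence of such replacements terminates.

We claim that $U$ is independent of $\mathcal W$ if no member of $\mathcal W$ contains $U$.
When all members have dimension at most $\dim U$, this follows from Proposition~\ref{disjoint} and Lemma~\ref{retract}.
Otherwise that special case allows us to replace a member of greatest dimension, and repeating this proves the claim.

Now let $\mathcal W=\{U_1,\dots,U_r\}$.
By the claim we can replace any maximal member that is not contained in $U$.
So we may assume that each member is contained in some $U\cap U_j$, and then Lemma~\ref{retract} applies.
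\end{proof}

We will use the theorem in the following form.
Let $t_1,\dots,t_n$ be algebraically independent over $k(x)$.
Call a field {\em straight} if it is of the form $E=k(\psi x,t_j:j\in J)^{\alg}$, for a homomorphism $\psi$ and a subset $J$.
As for flats, let $\Omega_E$ be generated by the division points of $\psi x$ and the fields $k(t_j)^{\alg}$ with $j\in J$.

\begin{corollary}
\label{straight}
If $E,E_1,\dots,E_r$ are straight then so are the $E\cap E_j$, and
$$E\cap\Omega E_1\cdots E_r\subseteq\Omega_E(E\cap E_1)\cdots(E\cap E_r).$$
\end{corollary}

\begin{proof}
Replace each $t_j$ by an interalgebraic point on an elliptic curve over $k$, and append these points to $x$.
\end{proof}

\bigskip
\section{Taylor expansions}
\label{taylor}

\noindent
Let $L$ be a finite extension of $K$, always taken large enough for the objects under discussion.
Let $C$ be the curve with function field $kL$, and $c=c_0$ its generic point.
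A separating element $t\in L$ determines the Taylor homomorphism
$$\tau:f\mapsto\sum_{i\geq0}D^{(i)}(f)\epsilon^i,\qquad\tau(t)=t+\epsilon,$$
from $\mathbb D:=(\ns L)^{\sep}$ to $\mathbb D[[\epsilon]]$.
By overspill, its field of constants is $\UU^{>0}$.
The Wronskian criterion for linear dependence says that
\begin{equation}
\label{wronsk}
\mathbb D\otimes_{\UU^{>0}}\mathbb D\to\mathbb D[[\epsilon]],\quad f\otimes g\mapsto f\tau(g),\quad\text{is injective.}
\end{equation}
If $b>0$ then the $D^{(i)}$ preserve $\mathbb D\cap\UU_{<b}$.
Indeed, this field is separably algebraic over $\ns L\cap\UU_{<b}$, and $h(D^{(i)}f)=O(h(f)+1)$ for $f\in\ns L$.

Suppose $x\in B(\ns L)$.
For each standard $m$ there is $a_m\in B(L)$ such that $x-a_m\in p^mB(\ns L)$.
Since multiplication by $p$ factors through Frobenius,
\begin{equation}
\label{leaf}
\tau x-x\equiv\tau a_m-a_m\pmod{\epsilon^{p^m}}.
\end{equation}
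In particular, the formal arc $\tau x-x$ has standard coefficients.

\begin{lemma}
\label{constants}
Suppose $E=k(c_I,x)^{\alg}$ is a flat of level $0$, with $x\in B(\KK)$ and $0\in I$.
There are $\gamma\in B(K_0)$ and an abelian subvariety $G\leq B$ such that
$$E\cap\UU^{>0}=k\big(c_{I\setminus\{0\}},(x-\gamma)\bmod G\big)^{\alg},$$
and $E$ is algebraically independent from $\UU^{>0}$ over this field.
\end{lemma}

\begin{proof}
Let $W\subseteq C\times B$ be the locus of $(c,x)$ over $\UU^{>0}$, and let $G$ be the largest abelian subvariety of $B$ that stabilises $W$.
Then $\dim W\geq\dim G+1$.
Comparing transcendence degrees, it suffices to find $\gamma$ such that $x-\gamma$ is rational over $\UU^{>0}$ modulo $G$.
We work modulo $G$, so that $W$ has finite stabiliser.

By~\eqref{wronsk}, $W$ is the Zariski closure over $\mathbb D$ of $(\tau c,\tau x)$.
So $W_0:=W-x$ is the closure of $(\tau c,\tau x-x)$, and is defined over $K_0$.
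It follows that $x$ is algebraic over $\UU^{>0}K_0$.
These two fields are independent over $k$, so we can specialise $W$ to a variety $W_1$ over $k$, and $x$ to a $K_0$-point $\gamma$, with $W_1-\gamma=W_0$.
Then $W=W_1+(x-\gamma)$, and so $x-\gamma$ is rational over $\UU^{>0}$.
\end{proof}

The same holds at the other end.

\begin{lemma}
\label{small}
Suppose $E=k(c_I,x)^{\alg}$ is a flat of top $b$, with $x\in B(\KK)$ and $b\in I$.
There are $\gamma\in B(K_b)$ and an abelian subvariety $G\leq B$ such that
$$E\cap\UU_{<b}=k\big(c_{I\setminus\{b\}},(x-\gamma)\bmod G\big)^{\alg}.$$
\end{lemma}

\begin{proof}
Put $\mathbb S:=\UU_{<b}$.
Let $W$ be the locus over $\mathbb S$ of $v=(c_b,x)\in\operatorname{Jac}(C_b)\times B$, and let $G$ be the largest abelian subvariety that stabilises it.
Then $G\subseteq B$ and $\dim W\geq\dim G+1$.
As before we work modulo $G$, and it suffices to show that $v$ is the sum of an $\mathbb S$-point and a $K_b$-point.

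The translates of $W$ form a closed subset of a Chow variety.
Let $\Phi\subseteq\mathbb S$ be the algebraic closure of its field of definition.
Some translate $W'=W-u$ is defined over $\Phi$, and $u$ is rational over $\mathbb S$.
Put $z:=v-u$, a generic point of $W'$ over $\mathbb S$.
If $z_1,\dots,z_n$ are its conjugates over $\KK$, choose a $\KK$-point $z'$ with $nz'=\sum_iz_i$.
Then $z-z'$ is rational over $\mathbb S$, and the level of $z'$ is at least that of $z$.
Let $a$ be the level of $\Phi(z)$.
If $a\geq b$ then $z'$ is a $K_b$-point by~\eqref{northcott}, and we are done.

Otherwise twist so that $a=0<b$, and choose $L$ so that $z'$ is rational over $\ns L$ and $z$ and $W'$ are defined over $\mathbb D$.
By~\eqref{leaf} for $z'$, the arc $\lambda:=\tau z-z$ has coefficients in $\mathbb S$.
So do the equations of $\tau W'$.
As $z+\lambda\in\tau W'$ and $z$ is generic over $\mathbb S$, we get $\tau W'=W'+\lambda$.
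Thus $\tau$ preserves the set of translates of $W$, and hence $\Phi\subseteq\UU^{>0}$.
But then $\tau W'=W'$, so $\lambda$ lies in a finite stabiliser.
Since it vanishes at $\epsilon=0$, it is zero.
So $z$ has positive level as well, contradicting $a=0$.
\end{proof}

We now describe the action of $\tau$ on a flat $E$ as in Lemma~\ref{constants}.
After subtracting $\gamma$ and applying an isogeny, $x=(x',x'')\in G\times B''$ with $x''$ of positive level.
Put $\zeta:=(c_{I\setminus\{0\}},x'')$.
Then $\xi:=(c_I,x)$ is the generic point $(\zeta,c,x')$ of a product
\begin{equation}
\label{product}
X=X_0\times C\times G.
\end{equation}
We also view $\xi$ as an internal section $\ns C\to\ns X$.
By~\eqref{leaf}, $\tau$ acts on $k(X)=k(\xi)$, modulo $\epsilon^{p^m}$, by
$$(\zeta,c,x')\mapsto\big(\zeta,\ \tau c,\ x'+a_m(\tau c)-a_m(c)\big)$$
for a morphism $a_m:C\to G$.
So the $D^{(i)}$ preserve $\mathcal O_X$ over the open subset of $C$ on which $t$ is an \'etale coordinate.
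Changing the coordinate replaces them by $\mathcal O_C$-linear combinations, and near each point of $C$ we use one that is \'etale there.
We obtain a formal arc through each point of $X$, which we call its {\em leaf}.
By Lemma~\ref{constants} and~\eqref{wronsk}, $(\tau c,\tau x'-x')$ is Zariski dense in $C\times G$.
Hence {\em a closed subset of $X$ that contains the leaves through its points is the preimage of a closed subset of $X_0$}.

For a closed subscheme $Z$ of a projective variety over $k$, and a $\UU$-point $\xi$ not in $Z$, we write $h_Z(\xi)$ for the degree of $\xi^*Z$, normalised like the absolute height.

\begin{proposition}
\label{gcd}
Let $x\in B(\KK)$ be free, and let $b$ be the top of $\xi=(c_I,x)$.
If $Z$ has codimension at least two in $X=\prod_iC_i\times B$, then $h_Z(\xi)=o(p^b)$.
\end{proposition}

\begin{proof}
We use induction on $(\dim X,\dim Z)$.
We are free to twist, to pull back along covers of the $C_i$ and isogenies, and to replace $Z$ by its reduced irreducible components.
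So assume that $Z$ is integral and that $\xi$ has level $0$.
Then $b>0$, as otherwise $X$ is a curve.
If $0\in I$ put $(X^+,Z^+)=(X,Z)$, and otherwise put $(X^+,Z^+)=(C\times X,C\times Z)$.
We may identify $X^+$ with a product~\eqref{product}, of which $\xi$ is a section.

We first count the points of $\xi^{-1}(Z^+)$ without multiplicity.
Fix an ample line bundle $\mathcal H$ on $X^+$ and a standard $M$.
If a section of $\mathcal H^n$ vanishes to order $i$ along the leaves through all points of $Z^+$, then its next Taylor coefficient is a section of $\mathcal H^n\otimes\omega_C^i$ on $Z^+$.
So vanishing to order $Mn$ imposes $O(n^{\dim Z^++1})$ linear conditions, and for large standard $n$ some nonzero section satisfies them.
Its pullback by $\xi$ is nonzero, by Proposition~\ref{generic}, and vanishes to order $Mn$ at each point of $\xi^{-1}(Z^+)$.
There are therefore at most $\deg(\xi^*\mathcal H)/M$ such points.
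As $M$ was arbitrary, their number is $o(p^b)$.

Next, let $Z^\sharp$ be defined by the ideal generated by all the $D^{(i)}f$, for $f$ in the ideal of $Z^+$.
Those with $i\leq N$ suffice, for some standard $N$.
As $D^{(i)}$ lowers orders of vanishing by at most $i$, the previous paragraph gives
$$h_Z(\xi)\leq h_{Z^\sharp}(\xi)+o(p^b).$$
Now $Z^\sharp$ contains the leaves through its points, so as a set it is the preimage of some $Z_0\subseteq X_0$ of codimension at least two.
If $(\dim X_0,\dim Z_0)<(\dim X,\dim Z)$, we finish by applying the induction hypothesis to $\zeta$.

Otherwise $0\notin I$ and $G=0$.
Then $X_0=X$ and $\zeta=\xi-\gamma$, where $\gamma:C\to B$ is nonconstant because $\xi$ has level $0$.
Moreover $Z_0+\gamma(C)\subseteq Z$ and $\dim Z_0=\dim Z$.
So $Z$ is stable under the nonzero abelian subvariety generated by $\gamma(C)-\gamma(C)$, and we apply the induction hypothesis in the quotient.
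\end{proof}

\bigskip
\section{The rational elements of a flat}
\label{rational}

\noindent
We will use the following positivity statement, which is valid in every characteristic.

\begin{fact}
\label{positivity}
Fix $g\geq 2$ and a projective embedding of the coarse moduli space $\overline M_g$.
There is a constant $N$ with the following property.
If $\mathcal D\to C'$ is a stable curve of genus $g$ over a smooth projective curve, with smooth generic fibre and a section $s$, then the moduli map $C'\to\overline M_g$ has degree at most $N\deg s^*\omega_{\mathcal D/C'}$.
\end{fact}

Indeed, the Hodge index theorem gives $\omega^2\leq 4g(g-1)\deg s^*\omega$, as in~\cite{szpiro}, and $\omega^2$ is the degree of an ample class on $\overline M_g$~\cite{cornalba}.
For the second step one may instead combine~\cite{kollar} with the slope inequality of~\cite{moriwaki}.

Until the end of the proof of Theorem~\ref{key}, we fix a flat $E=k(c_I,x)^{\alg}$ of level $0$ and top $b>0$, with $0,b\in I$, and an element $y\in E\cap\KK$.
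Put
$$E':=E\cap\UU^{>0},\qquad E'':=E\cap\UU_{<b}.$$
Subtract from $x$ the points $\gamma$ of both Lemma~\ref{constants} and Lemma~\ref{small}, and write $X$ and $\xi=(\zeta,c,x')$ as in~\eqref{product}.
Then $E'=k(\zeta)^{\alg}$ and $E''=k(\rho\xi)^{\alg}$, where $\rho$ forgets $c_b$ and divides $B$ by an abelian subvariety.
Choose $L$ so that $\xi$ and $y$ are rational over $\ns L$, and so that some morphism $C\to G$ has an image whose differences generate~$G$.
Replacing $y$ by a power $y^{p^e}$, assume that it is separable over $k(\xi)$.
Let $\nu:\tilde X\to X$ be the normalisation of $X$ in $k(\xi,y)$, with generic point $\eta$.
We view $\eta$ as an internal section $\ns C\to\ns\tilde X$.

The $D^{(i)}$ act on $k(\tilde X)$.
Call a prime divisor $P\subset\tilde X$ that dominates $C$ {\em polar} if they do not all preserve its local ring $\mathcal O_P$.
Call a closed subset $Z\subset\tilde X$ {\em negligible} if $h_Z(\eta)=o(p^b)$.
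Fibres over $C$ are negligible, and so are subsets of codimension at least two, by Proposition~\ref{gcd}.

\begin{lemma}
\label{polar}
Polar divisors are negligible.
\end{lemma}

\begin{proof}
Cover a polar divisor $P$ by finitely many affine open subsets $V$ of $\tilde X$, each meeting $P$ and lying over a coordinate chart of $C$.
For each $V$ there is $f\in\mathcal O(V)$ with some $D^{(i)}f\notin\mathcal O_P$.
Write $D^{(i)}f=w/u$ with $u,w\in\mathcal O(V)$, where $u$ vanishes on $P$ and $w$ does not.
At a point of $\ns C$ that $\eta$ maps into $V$, the function $f(\eta)$ is regular, and hence so is $D^{(i)}(f(\eta))$.
So $w(\eta)$ vanishes there to at least the order of $u(\eta)$.
The multiplicity of $\eta^*P$ at this point therefore equals that of $\eta^*(P\cap\{w=0\})$, and the latter subscheme has codimension two.
\end{proof}

Along the remaining divisors, any ramification comes from $X_0$.

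\begin{lemma}
\label{nonpolar}
Suppose $P$ dominates $C$ and is not polar, and that $\nu$ is not \'etale at its generic point.
Then $\nu(P)=Q\times C\times G$ for a prime divisor $Q\subset X_0$.
Moreover, there is a complete discrete valuation ring $O$ dominating $\mathcal O_Q$ with the following property.
If $R_O$ is the local ring of $(C\times G)_O$ at the generic point of its special fibre, then some compositum of $k(\tilde X)$ and $\operatorname{Frac}R_O$ over $k(X)$ has a valuation ring that dominates $\mathcal O_P$ and is unramified over $R_O$.
\end{lemma}

\begin{proof}
For each $n$, $\tau$ induces compatible automorphisms of $\mathcal O_P[\epsilon]/\epsilon^n$ and $\mathcal O_{\nu(P)}[\epsilon]/\epsilon^n$.
So the $D^{(i)}$ preserve the Fitting ideal of $\Omega^1_{\mathcal O_P/\mathcal O_{\nu(P)}}$.
This is a positive power of the maximal ideal, so they preserve the maximal ideal too.
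Hence $\nu(P)$ contains the leaf through its generic point, and has the stated form.

Write $\widehat{\mathcal O}_Q=\kappa[[z]]$, so that $\widehat{\mathcal O}_{\nu(P)}=\Phi[[z]]$ with $\Phi=\kappa(C\times G)$.
Here $\tau$ fixes $\kappa$ and $z$, and maps $\Phi$ into $\Phi[[\epsilon]]$.
By the density of the leaves, $\Phi$ and $\tau\Phi$ are algebraically independent over $\kappa$ in $\Psi:=\Phi((\epsilon))^{\alg}$.
By Krasner's lemma, $\operatorname{Frac}\widehat{\mathcal O}_P=\Phi((z))[T]/(f)$ for a separable monic $f\in\Phi[z][T]$.
As $\tau$ extends to $\widehat{\mathcal O}_P$, the base changes of $\widehat{\mathcal O}_P$ to $\Phi[[z,\epsilon]]$ along $\tau$ and along the inclusion are isomorphic.
Hence $f$ has a root in $\Psi((z))[T]/(f^\tau)$.

Truncating this root we get, for any given $N$, an $r\in\Psi[z,z^{-1}][T]$ such that $f(r)\in z^N\Psi[z][T]$ modulo $f^\tau$.
By independence, the finitely many coefficients involved can be specialised over $\Phi^{\alg}$ into $\Phi^{\alg}$, in such a way that those of $f^\tau$ go into $\kappa^{\alg}$.
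The specialisation of $f^\tau$ has a root in a finite extension $O=\kappa^{\alg}[[z']]$ of $\kappa^{\alg}[[z]]$.
So $f$ has a root modulo $z^N$ in $\Phi^{\alg}((z'))$.
If $N$ was large it has a true root there, by Hensel's lemma.

The union of the fields $\Phi'((z'))$, for $\Phi'$ finite over $\kappa^{\alg}\Phi$, is henselian and dense in $\Phi^{\alg}((z'))$.
So it contains this separable root, and we may take $\Phi'$ separable over $\kappa^{\alg}\Phi$.
Since $\Phi'[[z']]$ is unramified over $R_O$, the lemma follows.
\end{proof}

\begin{theorem}
\label{key}
Suppose $E=k(c_I,x)^{\alg}$ is a flat of level $0$ and top $b>0$, with $0,b\in I$.
Then
$$E\cap\KK\subseteq\Omega_E\cdot(E\cap\UU^{>0})\cdot(E\cap\UU_{<b}).$$
\end{theorem}

\begin{proof}
The right-hand side is perfect, so it suffices to show that it contains our element $y$.
Given any morphism $\gamma:C\to G$ over $k$, consider the curve through $\xi$
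$$j:C_E\to X_E,\qquad c'\mapsto\big(\zeta,\ c',\ x'+\gamma(c')-\gamma(c)\big).$$
As $\nu$ is \'etale at $\eta$, a unique component of $C_E\times_X\tilde X$ passes through $(c,\eta)$.
Let $D$ be its normalisation, and $s\in D(E)$ the marked point.
Then $D\to C_E$ is \'etale at $s$, and $D$ has genus at least two.

{\em Claim: The pointed cover $(D,s)\to(C,c)$ is defined over $E''$.}
Choose a normal projective variety $X'$, generically finite over $\tilde X$, over which $D$ extends to a stable curve $\mathcal D$ and $s$ to a section.
Let $\eta'\in X'(E)$ be its generic point.
The form $dt$ gives a nonzero rational section of $\mathcal L:=s^*\omega_{\mathcal D/X'}$.

We show that $dt$ does not vanish along a prime divisor $P'\subset X'$ whose image $P\subset\tilde X$ is a non-polar divisor dominating $C$.
If $\nu$ is \'etale at the generic point of $P$, pull back the \'etale locus of $\nu$ along $j$.
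Otherwise, pull back an \'etale $(C\times G)_O$-scheme that has the valuation ring of Lemma~\ref{nonpolar} as a local ring.
In either case we obtain, over a complete discrete valuation ring $R$ dominating $\mathcal O_{P'}$, a birational model of $D$ that is \'etale over $C_R$ and to which $s$ extends as a section.
On this model $dt$ generates the relative canonical sheaf along $s$.
The sheaf $\omega_{\mathcal D}^{3}$ is globally generated over $R$, and its sections are regular on every smooth model of $D$, by the minimality of the stable model.
So a generator of $\mathcal L^{3}$ at $P'$ lies in $R\,(dt)^{3}$, as required.

By Lemma~\ref{polar}, the zeros of $dt$ therefore lie over a negligible subset of $\tilde X$.
So the degree of $\eta'^*\mathcal L$ is at most $o(p^b)$.
By Fact~\ref{positivity} the moduli point of $D$ has height $o(p^b)$, and hence $D$ is defined over $E''$.
There are only finitely many separable maps $D\to C$ by de Franchis' theorem~\cite{samuel}, so ours is defined over $E''$.
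So is $s$, which lies over $c$.
This proves the Claim.

The morphism $D\to\tilde X$ is the unique lift of $j$ that takes $s$ to $\eta$, so it is defined over the perfect closure of $E''(\eta)$.
Evaluate it at a generic point of $D$.
We find that if $c'$ is generic in $C$ over $E$, then some point of $\tilde X$ above $j(c')$ is rational over the perfect closure of
$$k(\eta)\cdot k(\rho\xi,c')^{\alg}.$$
This is an algebraic statement about a generic point $\eta$ of $\tilde X$.
The new point is again generic, and $\rho j(c')$ is rational over $k(\rho\xi,c')$.
So we can iterate.
Do so $m$ times, with independent generic points $c_1',\dots,c_m'$, using alternately a $\gamma$ whose differences generate $G$ and $\gamma=0$.
For large even $m$ we obtain a point $\eta^\sharp$ above
$$\xi^\sharp=(\zeta,\ c_m',\ x'+w),$$
where $(c_m',w)$ is generic in $C\times G$ over $E$, such that $\eta^\sharp$ is rational over the compositum of $E$ and $N:=E''(c_1',\dots,c_m')^{\alg}$.

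The fields $E$, $N$ and $E^\sharp:=k(\xi^\sharp)^{\alg}$ are straight with respect to the generic point $(x,w)$ of $B\times G$ and a suitable set of further transcendentals.
We have
$$E^\sharp\cap E=k(\zeta)^{\alg},\qquad E^\sharp\cap N=k(\rho\xi^\sharp)^{\alg}.$$
By Corollary~\ref{straight}, $\eta^\sharp$ is rational over $\Omega_{E^\sharp}k(\zeta)^{\alg}k(\rho\xi^\sharp)^{\alg}$.
An isomorphism $E^\sharp\to E$ over $k$ taking $\eta^\sharp$ to $\eta$ now gives $y\in\Omega_EE'E''$.
\end{proof}

We need a relative version of the theorem, in which $0$ and $b$ are not required to be in the index set.

\begin{proposition}
\label{relative}
Let $E=k(c_J,u)^{\alg}$ be a flat of positive rank, level $0$ and top $b$.
Let $E_1,\dots,E_r$ be flats of level $\geq0$ and top $\leq b$, each of which either has top $<b$ or has a span that does not contain $E$.
Then every element of $E\cap\KK E_1\cdots E_r$ lies in the compositum of $\Omega_E$ with finitely many flats from the following list:
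\begin{itemize}
\item[(i)] flats $k(c_J,\psi u)^{\alg}$ of smaller rank than $E$;
\item[(ii)] $E\cap\UU^{>0}$, if $0\in J$;
\item[(iii)] $E\cap\UU_{<b}$, if $b\in J$.
\end{itemize}
\end{proposition}

\begin{proof}
Note that $b>0$, by~\eqref{northcott}.
Let $\tilde E=k(c_I,v)^{\alg}$ be the join of $E$, the $E_l$, $K_0$ and $K_b$, where $u=\varpi v$ for a projection $\varpi$.
Put $\tilde E_0:=\tilde E\cap\UU^{>0}$ and $\tilde E_b:=\tilde E\cap\UU_{<b}$.
By~\eqref{modular}, the given element $z$ lies in $(\tilde E\cap\KK)E_1\cdots E_r$.

Call a straight field {\em harmless} if it contains $c_I$ but not $u$.
Its intersection with $E$ is then of type~(i).
By Theorem~\ref{key} and Remark~\ref{joins}, $z$ lies in the compositum of $\tilde E_0$, $\tilde E_b$, the division points of $v$, and finitely many harmless fields, among which we include $k(c_I)^{\alg}$.
By Corollary~\ref{straight} it suffices, for $i\in\{0,b\}$, to make $\tilde E_i$ straight if $i\in J$, and to replace it by a harmless field if $i\notin J$.

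By Lemmas~\ref{constants} and~\ref{small}, $\tilde E_i=k(c_{I\setminus\{i\}},(v-\gamma_i)\bmod G_i)^{\alg}$ for a $K_i$-point $\gamma_i$.
If $i\in J$, replace $v$ by $v-\gamma_i$ and $u$ by $u-\varpi\gamma_i$.
This changes none of our fields, and makes $\tilde E_i$ straight.
If $i\notin J$ and $\varpi G_i\neq0$, then $\tilde E_i$ is contained in a harmless field.

There remains the case where $i\notin J$ and $\varpi G_i=0$.
Here $\varpi\gamma_i$ is not a $k$-point, since $E\not\subseteq\tilde E_i$.
Take new copies $K^{(2)},\dots,K^{(m)}$ of $K^{(1)}:=K_i$, algebraically independent over $\tilde E$, and let $\gamma^{(j)}$ be the copy of $\gamma_i$ over $K^{(j)}$.
Put
$$v_j:=v+\sum_{l\leq j}(-1)^l\gamma^{(l)},\qquad N_j:=k_1(v_j)^{\alg},\qquad\text{where }k_1:=k(c_{I\setminus\{i\}}).$$
Apart from $\tilde E_i$, every algebraically closed field in our compositum contains $K_i$.
Adjoin the new copies to each of them and take algebraic closures.
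Let $S$ be the compositum of the resulting fields with the division points of $v$.
Then $z\in SN_0\cap SN_1$.

Suppose that $z\in SN_{j-1}\cap SN_j$ with $j<m$.
There is an automorphism that fixes $N_j$, interchanges $K^{(j)}$ with $K^{(j+1)}$, and fixes the other copies.
It preserves $S$ and takes $N_{j-1}$ to $N_{j+1}$.
By~\eqref{modular}, $S(z)$ is generated over $S$ by elements of $N_j$, so it too is preserved.
Hence $z\in SN_{j+1}$.
By induction, $z\in SN_m$.

For large even $m$, the point $w:=v_m-v$ is generic over $\tilde E$ in the abelian subvariety $H$ generated by differences of points on the locus of $\gamma_i$, and $\varpi H\neq0$.
Pass to the generic point $(v,w)$, and add a transcendence basis for the new copies over $K_i(w)$ to our transcendentals.
The enlarged fields are straight if the original ones were, and their intersections with $E$ have not changed.
Finally, $N_m$ lies in the harmless field $k(c_I,v+w)^{\alg}$.
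If both values of $i$ fall under this case we repeat the argument, including the first set of new copies in $k_1$.
\end{proof}

This already suffices when $A$ is simple.

\begin{corollary}
\label{simple}
Suppose $A$ is geometrically simple and $\pi:Y\to A_K$ is finite.
Outside finitely many lifted cosets with direction $A$, the points of $Y(K)$ lie over a finite union of sums of $F$-orbits.
\end{corollary}

\begin{proof}
By saturation it suffices to take $y\in Y(\ns K)$ such that $x=\pi(y)$ is not sparse, and to show that $y$ lies in the extension of a standard lifted coset with direction $A$.
As $A$ is simple, $x$ is free.
Let $E=k(c_0,x)^{\alg}$ and $E'=E\cap\UU^{>0}$.
By Proposition~\ref{relative} and~\eqref{modular}, $E\cap\KK=\Omega_E(E'\cap\KK)$.
Now $E'$ is either $k$ or $k(x-\gamma)^{\alg}$.
In the latter case we twist it to level $0$ and apply the proposition with $J=\emptyset$, to get $E'\cap\KK\subseteq\Omega_{E'}$.
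So in both cases $E\cap\KK=\Omega_E$.

Hence, for some $N$, we have $x=a+N\mu$ with $a\in A(K)$, $\mu\in A(\ns K)$, and $y$ rational over $K^{\alg}(\mu)$.
As $\ns K$ is regular over $K$, $y$ is rational over $K(\mu)$.
So $y=\phi(\mu)$ for a rational map $\phi:A_K\to Y$, which is a morphism because $\pi$ is finite.
\end{proof}

\bigskip
\section{Isotrivial Bombieri-Lang}
\label{bl}

\noindent
We return to an arbitrary finite morphism $\pi:Y\to A_K$.
Fix $T\geq3$ in $\ns\ZZ$ and a point $y\in Y(\ns K)$ of height at most $T$, and put $x:=\pi(y)$.

We may assume that $\pi:Y\to\pi(Y)$ is \'etale at $y$.
To see this, choose $x_0=x$ and $x_m\in A(\ns K)$ with $x_m-px_{m+1}\in A(K)$.
The field $K'=\bigcup_mK(x_m)$ satisfies $K'=K'^p(t)$ for a separating element $t$ of $K$, so $\ns K$ is separable over $K'$.
Hence $y$ is separable over some $K(x_m)$.
Replace $Y$ by the locus of $(y,x_m)$ over $K$, and $\pi$ by the second projection.
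Lifted cosets of the new variety map to lifted cosets of the old one.

Let $\mathfrak M_1\subseteq\mathfrak N$ be the definable closure of $(T,y)$, let
$$\mathcal Z:=\{n\in\ns\ZZ\cap\mathfrak M_1:n=O(\log T)\},$$
and let $\mathfrak M_0$ be the definable closure of $T$ and $\mathcal Z$.
Since all standard functions are in the language, $\mathfrak M_0\preceq\mathfrak M_1\preceq\mathfrak N$.
In particular, a finite set that is definable over $\mathfrak M_0$ is contained in $\mathfrak M_0$.
Our goal is to show that $y$ lies in an internal lifted coset that belongs to $\mathfrak M_0$.

Call a $\KK$-point {\em admissible} if it is obtained from $x$ and from standard points by forming tuples, applying homomorphisms, dividing by positive integers, and twisting by $\sigma^n$ with $n\in\mathcal Z$.
Admissible points lie in $\mathfrak M_1$, and unless they are $k$-points their levels and tops lie in $\mathcal Z/\ZZ$.
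Removing the terms one at a time in order of level, we see that an admissible sparse point involves only $K_i$ with $i\in\mathcal Z/\ZZ$.
It therefore lies in $\mathfrak M_0$.
Call a flat $k(c_I,u)^{\alg}$ {\em admissible} if $u$ is admissible and $I\subset\mathcal Z/\ZZ$.
From now on all twists are by elements of $\mathcal Z$.
Twists and joins of admissible flats are admissible, as are the flats that Proposition~\ref{relative} lists for an admissible $E$.

\begin{lemma}
\label{distinct}
There are automorphisms $\theta_1,\theta_2,\dots$ of $\mathfrak N$ over $\mathfrak M_0$ such that, for all admissible flats $E,E'\not\subseteq\mathfrak M_0$,
\begin{itemize}
\item[(a)] $E$ and $\sigma^nE$ have different spans if $n\in\mathcal Z\setminus\ZZ$, and
\item[(b)] $\theta_jE$ and $\theta_{j'}E'$ have different spans if $j\neq j'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u\in B(\KK)$ and $u'$ be the free points of $E$ and $E'$.
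They are not in $\mathfrak M_0$.

For~(a) we may change the sign of $n$, and change $n$ by a standard amount.
So assume that $\sigma^n$ acts on $B$ as an infinite power of a Frobenius endomorphism that commutes with $\End(B)$.
If the spans agree then some $(N\sigma^n-\psi)u$ is sparse, and so lies in $\mathfrak M_0$.
Comparing eigenvalues shows that $N\sigma^n-\psi$ is an internal isogeny.
As $B(L^{\perf})$ has finite torsion, its fibres contain only finitely many points over $\ns(L^{\perf})$.
So $u\in\mathfrak M_0$, a contradiction.

For~(b), choose the $\theta_j$ so that the type of $\theta_jy$ over $\mathfrak M_0$ and the earlier $\theta_{j'}y$ is finitely satisfiable in $\mathfrak M_0$.
If the spans agree and $j'<j$, then
$$N\theta_{j'}u'-\psi\theta_ju=\sum_l\sigma^{n_l}\gamma_l$$
for some standard $\gamma_l$, a standard $M$, and some $n_l$ with $|n_l|\leq M\log T$.
By finite satisfiability such $n_l$ also exist when $\theta_ju$ is replaced by some point $u_0\in\mathfrak M_0$.
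Applying $\theta_{j'}^{-1}$, they exist for $Nu'-\psi u_0$.
They can then be found in $\mathfrak M_1$, and hence in $\mathcal Z$.
So $u'\in\mathfrak M_0$, again a contradiction.
\end{proof}

Let $\Omega_0\subseteq\mathfrak M_0$ be the algebraic closure of the field generated by the admissible points that lie in $\mathfrak M_0$.
Let $\Omega\subseteq\KK\Omega_0$ be generated over $\Omega_0$ by all admissible points.
Galois automorphisms commute with twisting, and the next proposition says that, over $\Omega$, this is the only reason for $y$ to be rational.

\begin{proposition}
\label{galois}
If $g\in\Gal(\Omega^{\alg}/\Omega)$ commutes with $\sigma^n$ for all $n\in\mathcal Z$, then $g$ fixes $y$.
\end{proposition}

\begin{proof}
For a finite family $\mathcal F$ of admissible flats let $R(\mathcal F):=\Omega\prod_{E\in\mathcal F}E$, which is Galois over $\Omega$.
Call $\mathcal F$ {\em good} if $g$ fixes $R(\mathcal F)\cap\KK\Omega_0$ pointwise.
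Equivalently, $g$ agrees on $R(\mathcal F)$ with an element of $\Gal(\UU/\KK\Omega_0)$.
As both automorphisms commute with twisting, goodness is unaffected when the members of $\mathcal F$ are twisted, each by its own exponent.
It suffices to prove that all families are good.

By a {\em slice} of a flat $E$ we mean a flat $E\cap\UU^{\geq a}\cap\UU_{\leq b}$ that has the same span as $E$.
A slice of a slice is a slice, and two slices of $E$ with the same level are nested.
Call $\mathcal F$ {\em tidy} if, for each $\mathcal Z$-orbit of spans, the members with span in that orbit are twists of slices of a single flat.
We can achieve this for one orbit, without affecting the others, by twisting the relevant members to a common span, replacing each by their join, and twisting back.
So it suffices to treat tidy families.
Let
$$w_d(\mathcal F):=\sum_{E\in\mathcal F\text{ of rank }d}3^{\operatorname{trdeg}(E/k)}.$$
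We use induction on the sequence $(w_d)$, comparing two sequences at the greatest $d$ where they differ.
The empty family is good.

Discard the members contained in $\mathfrak M_0$, which lie in $\Omega_0$, and twist the others to level $0$.
If two of them now have the same span then, by Lemma~\ref{distinct}(a), they are slices of the same flat.
So they are nested, and we discard the smaller.
Thus $\mathcal F=\{E_1,\dots,E_r\}$, with distinct spans.
Let $b$ be the greatest top, and let $E_1$ have the greatest rank among the members of top $b$.

{\em Claim: Every $z\in E_1\cap\KK\Omega_0E_2\cdots E_r$ satisfies the conclusion of Proposition~\ref{relative} for $E_1$.}
We have $z\in\KK(\beta)E_2\cdots E_r$ for a finite tuple $\beta$ from $\Omega_0$.
Take $m>[\KK(\beta):\KK]$, and let $P$ be the compositum of $\KK$ with the $\theta_jE_i$ for $j\leq m$ and $i\geq2$.
The $\theta_j$ preserve $\KK$ and fix $\beta$, so $\theta_1z,\dots,\theta_mz$ all lie in $P(\beta)$.
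Hence
$$\theta_jz\in P(\theta_1z,\dots,\theta_{j-1}z)$$
for some $j\leq m$.
The automorphisms also fix the levels and tops of our flats, since these lie in $\mathcal Z/\ZZ$.
By Lemma~\ref{distinct}(b) and the choice of $E_1$, no $\theta_{j'}E_i$ of top $b$ with $(j',i)\neq(j,1)$ has a span containing $\theta_jE_1$.
So Proposition~\ref{relative} applies to $\theta_jz\in\theta_jE_1$, and applying $\theta_j^{-1}$ proves the Claim.

By~\eqref{modular},
$$R(\mathcal F)\cap\KK\Omega_0\subseteq\Omega E_2\cdots E_r\cdot(E_1\cap\KK\Omega_0E_2\cdots E_r).$$
So each element of the left-hand side lies in some $R(\mathcal F')$, where $\mathcal F'$ is obtained by replacing $E_1$ with at most two proper slices and finitely many flats of smaller rank.
To make $\mathcal F'$ tidy we need only alter members of smaller rank than $E_1$.
Then $\mathcal F'$ precedes $\mathcal F$ in our ordering, and so $g$ fixes the element.
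\end{proof}

\begin{proposition}
\label{definable}
The point $y$ lies in an internal lifted coset that belongs to $\mathfrak M_0$.
\end{proposition}

\begin{proof}
Choose an internal abelian subvariety $\Lambda\leq A$ over $\mathbb F_q$, of least dimension such that the coset $x+\Lambda$ belongs to $\mathfrak M_0$.

We first observe that if $\psi\in\mathfrak M_0$ is an internal homomorphism on $A$, defined over a standard finite field, and $\psi x\in\mathfrak M_0$, then $\psi\Lambda=0$.
By restriction of scalars we may assume that $\psi$ is defined over $\mathbb F_q$.
Let $\Lambda'$ be the reduced identity component of $\Lambda\cap\ker\psi$.
The $\ns K$-points of $x+\Lambda$ at which $\psi$ takes the value $\psi x$ form a set definable over $\mathfrak M_0$.
Their images in $A/\Lambda'$ differ by internally torsion points, which are $\mathbb F_q$-points.
So there are at most $(1+\sqrt q)^{2\dim A}$ such images.
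Hence $x+\Lambda'$ belongs to $\mathfrak M_0$, and $\Lambda'=\Lambda$.

Let $\mathbb L$ be the internal algebraic closure of the function field of $\Lambda$ over $\ns(K^{\alg})$, and let $\lambda\in\Lambda(\mathbb L)$ be the generic point.
Choose an internal place $\wp$ of $\mathbb L$ over $\ns(K^{\alg})$, with values in that field, such that $\wp\lambda=0$.
It commutes with twisting.
Put $x':=x+\lambda$, and let $\Omega'$ be generated over $\Omega_0$ by the division points of the twists of $x'$.

We claim that $\wp$ restricts to an isomorphism $\Omega'^{\alg}\to\Omega^{\alg}$.
Let $v$ be a finite tuple of twists of $x$, and $v'$ the corresponding tuple for $x'$.
Let $H$ be the smallest abelian subvariety modulo which $v$ lies in $\mathfrak M_0$.
Admissible sparse points lie in $\mathfrak M_0$, so the $H$-component of $v$ remains free when paired with any free admissible point of $\mathfrak M_0$.
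By Proposition~\ref{generic}, $v$ has transcendence degree $\dim H$ over $\Omega_0$.
On the other hand, after a twist making all exponents nonnegative, the observation above shows that $v'\equiv v$ modulo $H$.
So the transcendence degree of $v'$ over $\Omega_0$ is at most that of its specialisation $\wp v'=v$.
Hence $\wp$ is an embedding on $\Omega_0(v')$, and so on its algebraic closure.
This proves the claim, and $\wp\Omega'=\Omega$.

Let $y'\in Y(\Omega'^{\alg})$ be the point with $\wp y'=y$.
Let $\mathbb L_0$ be the union, over standard $N$, of the internal perfect closures of the fields $\ns(K^{\alg})(\lambda_N)$, where $\lambda_N\in\Lambda(\mathbb L)$ satisfies $N\lambda_N=\lambda$ and $\wp\lambda_N=0$.
It contains $\Omega'$, and its absolute Galois group commutes with twisting.
Transporting that group by $\wp$, Proposition~\ref{galois} shows that $y'$ is rational over $\mathbb L_0$.
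Being separable over $K(x')$, it is rational over the internal field $\ns(K^{\alg})(\lambda_N)$ for some standard $N$.

So $y'=\phi(\lambda_N)$ for an internal rational map $\phi:\Lambda\to Y$ with $\pi\phi(\mu)=x+N\mu$.
Since $\pi$ is finite, $\phi$ is a morphism, and $\phi(0)=\wp y'=y$.
As $Y\to\pi(Y)$ is \'etale at the rational point $y$, this lift is defined over $\ns K$.

Finally, $(x+\Lambda)(\ns K)$ is the union of finitely many cosets of $N\Lambda(\ns K)$.
So the one containing $x$ is definable over $\mathfrak M_0$, and contains a point $x_0=x+N\mu_0$ of $\mathfrak M_0$.
The morphism $\phi_0(\mu):=\phi(\mu+\mu_0)$ is one of the finitely many lifts of $\mu\mapsto x_0+N\mu$.
It therefore belongs to $\mathfrak M_0$, and $y\in\phi_0(\Lambda(\ns K))$.
\end{proof}

\begin{theorem}[Isotrivial Bombieri-Lang]
\label{main}
Suppose $K$ is a function field in one variable with constant field $\mathbb F_q$, $A$ is an abelian variety over $\mathbb F_q$, and $\pi:Y\to A_K$ is a finite morphism.
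There is an $m$ such that, for all $T\geq3$, the points of $Y(K)$ of height at most $T$ are contained in the union of at most $m(\log T)^m$ lifted cosets.
\end{theorem}

\begin{proof}
For a standard function $f$ of $r+1$ variables and a standard $M$, let $\Sigma_{f,M}(T)$ be the union of those lifted cosets that are coded by a value $f(T,n_1,\dots,n_r)$ with all $|n_i|\leq M\log T$.
It is a union of $O((\log T)^r)$ lifted cosets.
If the theorem fails, then no finite collection of the $\Sigma_{f,M}(T)$ covers the points of height at most $T$ for every $T$.
By saturation there are then $T\in\ns\ZZ$ and $y\in Y(\ns K)$, of height at most $T$, with $y$ in none of the $\ns\Sigma_{f,M}(T)$.
This contradicts Proposition~\ref{definable}.
\end{proof}

\begin{corollary}
\label{count}
In the situation of Theorem~\ref{main}:
\begin{itemize}
\item[(a)]
The number of points of $Y(K)$ of height at most $T$ that do not lie in the image of a nonconstant morphism from an abelian variety is $O((\log T)^m)$.
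\item[(b)]
If $Y(K)\neq\emptyset$ and $r$ is the greatest rank of a lifted coset, then the number $N(T)$ of points of $Y(K)$ of height at most $T$ satisfies, for large $T$,
$$T^{r/2}\ll N(T)\ll T^{r/2}(\log T)^m.$$
\end{itemize}
\end{corollary}

\begin{proof}
The points in~(a) can only be covered by singletons.
The lower bound in~(b) comes from a single lifted coset of rank $r$.
For the upper bound, note that $A(K)$ modulo torsion is a lattice for the N\'eron-Tate height.
So a coset of a subgroup of rank at most $r$ has $O(T^{r/2})$ points of height at most $T$, uniformly in the coset.
The fibres of $\pi$ have bounded size, and the bound follows.
\end{proof}

By Example~\ref{curves}, part~(a) cannot be improved except in the value of $m$.

\bigskip
\end{document}
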